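# Automatic groups need not be biautomatic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a group that is neither biautomatic nor CAT(0), although it has a subgroup of index two that is both. Thus an automatic group need not be biautomatic, and neither biautomaticity nor the CAT(0) property passes to finite extensions. We also construct a torsion-free automatic group with no biautomatic subgroup of finite index.

## 1. Introduction

Automatic groups have at most quadratic Dehn function [E+], and biautomatic groups have solvable conjugacy problem [GS1]. Olshanskii and Sapir showed that a quadratic Dehn function does not suffice to solve the conjugacy problem [OS1] or the isomorphism problem [OS2]. Automatic groups lie between these two settings:

$$\{\text{biautomatic}\}\subseteq\{\text{automatic}\}\subsetneq\{\text{at most quadratic Dehn function}\}.$$

Whether the first inclusion is strict has been open since the theory began. It is Gersten's problem (H6) in [BMS]; see also [E+] and the survey [Re]. Two related questions have also remained open. One asks whether a finite extension of a biautomatic group is biautomatic [E+, §4.1]. The other asks the same for CAT(0) groups, that is, groups acting properly and cocompactly by isometries on a CAT(0) space.

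The closest previous results concern other classes of groups.

- Bridson constructed combable groups that are not bicombable [B1], and combable groups with unsolvable conjugacy problem [B2].
- Miasnikov and Šunić separated Cayley automatic groups from Cayley biautomatic groups [MS].
- Leary and Minasyan constructed CAT(0) groups that are not biautomatic [LM]. Hughes and Valiunas found a hierarchically hyperbolic example [HV].

None of these constructions is known to yield an automatic group that is not biautomatic. We answer all three questions.

**Theorem A.** *There is a finitely presented group $G$ with a subgroup $H$ of index two such that:*

1. *$H$ is the fundamental group of a compact non-positively curved piecewise Euclidean 2-complex, and $H$ is biautomatic;*
2. *$G$ is not biautomatic and is not a CAT(0) group.*

*In particular, $G$ is automatic but not biautomatic.*

Corollary 9 gives a torsion-free version. Our second theorem shows that the difference between the two notions persists up to commensurability.

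**Theorem B.** *There is a torsion-free automatic group $E$ that has no biautomatic subgroup of finite index.*

Both groups have short explicit presentations, given in Sections 3 and 6. We do not decide whether every automatic group has solvable conjugacy problem (see [BRS]).

**The idea.** A biautomatic structure or a CAT(0) action assigns translation lengths to group elements. On a free centralizer these lengths are additive, up to bounded error. If two free centralizers have bases $(a_i)$ and $(c_i)$, and $\prod a_i^n$ is conjugate to $\prod c_i^n$ for every $n$, then the two bases must have the same total length.

In $G$ we use involutions to make certain free subgroups virtually centralizers, and the resulting equations are inconsistent. These involutions are absent from $H$. There the path $\prod a_i^n$ can be a zigzag, running beside a shorter straight path $\prod c_i^n$.

Translation numbers and the quasiconvexity of centralizers come from Gersten and Short [GS1]. Gersten used inconsistent translation lengths to exclude CAT(0) actions [Ge]. Theorem B uses ideas of Neumann and Reeves on regular cocycles [NR] and of Mosher on central loops [Mo]. It was suggested by the existence of weakly bounded cohomology classes that are not bounded [FS, AM].

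## 2. A linear relation between translation lengths

### Automatic structures

Let $\Gamma$ have a finite symmetric generating set $\Sigma$, with word length $|\cdot|$ and word metric $d$. For a word $w$, let $[w]$ be the element it represents. Let $w(t)$ be the element represented by its prefix of length $t$, with $w(t)=[w]$ for $t\ge |w|$.

A *biautomatic structure* is a regular language $L\subseteq\Sigma^*$ that maps onto $\Gamma$ and satisfies, for some $k$,

$$d(a\,u(t),v(t))\le k\quad\text{for all }t,\text{ whenever }u,v\in L,\ a,b\in\Sigma\cup\{1\},\ [v]=a[u]b. \tag{1}$$

An *automatic structure* is required to satisfy (1) only for $a=1$. We use the following standard facts [E+, §§2.4, 2.5, 4.1].

- Both properties are independent of $\Sigma$ and are preserved by direct products.
- We may assume that $L\to\Gamma$ is a bijection. We always do so.
- Finite extensions of automatic groups are automatic.
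- Finite-index subgroups of biautomatic groups are biautomatic.

Bounds written $O(1)$, and the word "bounded", may depend on the groups and structures involved. They do not depend on the elements considered.

Call $\varphi\colon\Gamma\to\mathbb R$ *tame* if there is a constant $\lambda$ such that

$$|\varphi(agb)-\varphi(g)|\le\lambda(|a|+|b|)\qquad(a,g,b\in\Gamma).$$

Fix a biautomatic structure $L$, and let $\ell(g)$ be the length of the word of $L$ representing $g$. An *$L$-path* is a path in the Cayley graph, starting anywhere, labelled by a subword of a word of $L$. A subset $Y\subseteq\Gamma$ is *quasiconvex* if for every $r$ there is $R$ such that every $L$-path with endpoints within $r$ of $Y$ stays within $R$ of $Y$.

The next lemma is standard; part (c) is from [GS1].

**Lemma 1.**

(a) *The function $\ell$ is tame.*

(b) *If $w$ is a subword of a word of $L$, then $|w|=\ell([w])+O(1)$.*

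(c) *The centralizer of any finite set is quasiconvex.*

*Proof.* (a) Let $u,v$ be as in (1). For $t\ge|u|$, the point $v(t)$ lies in a fixed ball of radius $k$. If $|v|-|u|$ were too large, then two prefixes of $v$ would have the same value and reach the same state of an automaton for $L$. Deleting the subword between them would contradict uniqueness. By symmetry, $|u|-|v|$ is also bounded above.

(b) Adding a prefix and a suffix of bounded length turns $w$ into a word of $L$. Now apply (a).

(c) Let $Y$ be the centralizer of a finite set $F$. By the extension just used and by (1), it suffices to consider a word $w\in L$ with $[w]\in Y$, read from $1$. For $f\in F$ we have $[w]=f[w]f^{-1}$. Repeated use of (1) gives $d(f\,w(t),w(t))\le k|f|$. So the tuple $(w(t)^{-1}f\,w(t))_{f\in F}$ lies in a fixed finite set. Elements giving the same tuple lie in the same right coset of $Y$. Hence $w(t)$ lies in one of finitely many fixed right cosets of $Y$, and so within bounded distance of $Y$. ∎

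### Additive functions

Let $K\le\Gamma$ be a free subgroup with a given finite basis. A product $gh$ of elements of $K$ is *reduced* if no cancellation occurs between the reduced words for $g$ and $h$. We call $\varphi$ *additive on $K$* if

$$\varphi(gh)=\varphi(g)+\varphi(h)+O(1)$$

for all reduced products $gh$ in $K$.

**Lemma 2.** *Let $Z$ be a central subgroup of $\Gamma$, possibly trivial, with $K\cap Z=1$. For every $R$ there is $R'$ with the following property. Let $gh$ be a reduced product in $K$, and let $\gamma_0,\dots,\gamma_n$ be a sequence from $1$ to a point of $ghZ$. If every $\gamma_j$ is within $R$ of $KZ$ and $d(\gamma_j,\gamma_{j+1})\le R$, then some $\gamma_j$ is within $R'$ of $gZ$.*

*Proof.* Choose $k_jz_j\in KZ$ within $R$ of $\gamma_j$, with $k_0=1$ and $k_n=gh$. The elements $(k_jz_j)^{-1}k_{j+1}z_{j+1}$ lie in a fixed finite set, so the elements $k_j^{-1}k_{j+1}$ do too. Thus $(k_j)$ moves from $1$ to $gh$ in the Cayley tree of $K$ by steps of bounded length. Since $g$ lies on the geodesic from $1$ to $gh$, some $k_j$ is within bounded distance of $g$. ∎

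**Proposition 3.** *Suppose that $\Gamma$ is biautomatic or CAT(0). Then there is a proper tame function $\ell\colon\Gamma\to[0,\infty)$ that is additive on every finitely generated free subgroup of finite index in the centralizer of a finite set.*

*Proof.* Let $K$ be such a subgroup, let $F$ be the finite set, and let $gh$ be a reduced product in $K$.

In the biautomatic case, use the function $\ell$ above. By Lemmas 1(c) and 2, the word of $L$ for $gh$ factors as $uv$ with $[u]=ge$ and $[v]=e^{-1}h$, where $|e|$ is bounded. By Lemma 1(a) and (b),

$$\ell(gh)=|u|+|v|=\ell(g)+\ell(h)+O(1).$$

In the CAT(0) case, fix a base point $o$ and put $\ell(\gamma)=d(o,\gamma o)$. This function is proper and tame. For $f\in F$, the displacement of $f$ is convex along the geodesic $[o,gho]$. It equals $d(o,fo)$ at both ends, so it is bounded along the geodesic.

Choose points along the geodesic at spacing at most $1$. By cocompactness, approximate them within bounded distance by orbit points $\gamma_jo$, beginning with $\gamma_0=1$ and ending with $gh$. By properness, the elements $\gamma_j^{-1}\gamma_{j+1}$ and $\gamma_j^{-1}f\gamma_j$ lie in a fixed finite set. As in Lemma 1(c), each $\gamma_j$ is within bounded distance of the centralizer, and hence of $K$. By Lemma 2, the geodesic passes within bounded distance of $go$. This gives additivity. ∎

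For a tame function $\varphi$, write

$$\varphi^\infty(g)=\lim_{n\to\infty}\varphi(g^n)/n$$

when the limit exists. In that case tameness gives

$$\varphi^\infty(hg^ph^{-1})=p\,\varphi^\infty(g)\qquad(h\in\Gamma,\ p\ge1). \tag{2}$$

Suppose that $\varphi$ is additive on $K$ and that $g\in K$ is cyclically reduced. Then $\varphi(g^{m+n})=\varphi(g^m)+\varphi(g^n)+O(1)$ for $m,n\ge1$. By the subadditive lemma, $\varphi^\infty(g)$ exists and

$$\varphi(g^n)=n\varphi^\infty(g)+O(1), \tag{3}$$

uniformly in $g$ and $n\ge1$. If $\varphi$ is proper and non-negative and $g\ne1$, then (3) implies $\varphi^\infty(g)>0$.

### The relation

For $m\ge2$, let $B_m$ be the right-angled Artin group of the cycle of length $2m$:

$$B_m=\langle x_i,y_i\ (i\in\mathbb Z/m)\mid [x_i,y_i]=[y_i,x_{i+1}]=1\rangle.$$

Put

$$a_i=x_iy_i,\qquad c_i=y_ix_{i+1},\qquad A=\langle a_0,\dots,a_{m-1}\rangle,\qquad C=\langle c_0,\dots,c_{m-1}\rangle.$$

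Killing the $y_i$ maps $B_m$ onto the free group on the $x_i$. Hence $A$ and $C$ are free on the displayed generators.

**Proposition 4.** *Suppose that $B_m\le\Gamma$, and that $\varphi\colon\Gamma\to\mathbb R$ is tame and additive on both $A$ and $C$. Then*

$$\sum_i\varphi^\infty(a_i)=\sum_i\varphi^\infty(c_i).$$

*Proof.* For $n\ge1$,

$$a_0^n\cdots a_{m-1}^n=x_0^ny_0^nx_1^ny_1^n\cdots x_{m-1}^ny_{m-1}^n=x_0^n\,(c_0^n\cdots c_{m-1}^n)\,x_0^{-n}.$$

By (3) and additivity,

$$\varphi^\infty(a_0^n\cdots a_{m-1}^n)=\varphi(a_0^n\cdots a_{m-1}^n)+O(1)=n\sum_i\varphi^\infty(a_i)+O(1).$$

The same holds for the $c_i$. The two left-hand sides are equal by (2). Divide by $n$ and let $n\to\infty$. ∎

## 3. The group $G$

Let $B=B_4$, and put

$$W=\langle B,\sigma,\rho\mid \sigma^2=\rho^2=1,\ [\sigma,a_i]=[\rho,c_i]=1\ (i\in\mathbb Z/4)\rangle.$$

Let $\hat W$ be a second copy of $W$, with its elements and subgroups marked by hats. Define

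$$G=\big\langle W,\hat W,s_i,t_i\ \big|\ s_0=1,\quad s_ic_i^2s_i^{-1}=\hat a_i,\quad t_i\hat c_i^{\,2}t_i^{-1}=a_i^3\quad(i\in\mathbb Z/4)\big\rangle.$$

This is the fundamental group of a graph of groups. Two vertices carry $B$ and $\hat B$, and they are joined by eight edges with infinite cyclic groups. Four leaves carry

$$A\times\langle\sigma\rangle,\qquad C\times\langle\rho\rangle,\qquad \hat A\times\langle\hat\sigma\rangle,\qquad \hat C\times\langle\hat\rho\rangle,$$

and they are attached along $A,C,\hat A,\hat C$ respectively.

*Proof of Theorem A(2).* All edge groups are torsion-free. Thus $\sigma$ fixes exactly one vertex of the Bass–Serre tree, and its centralizer fixes that vertex too. So the centralizer of $\sigma$ is $A\times\langle\sigma\rangle$. The same argument applies to the other three involutions. Each of $A,C,\hat A,\hat C$ therefore has index two in a centralizer.

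Suppose that $G$ is biautomatic or CAT(0), and take $\ell$ from Proposition 3. By Proposition 4 we may put

$$\alpha=\sum_i\ell^\infty(a_i)=\sum_i\ell^\infty(c_i),\qquad \hat\alpha=\sum_i\ell^\infty(\hat a_i)=\sum_i\ell^\infty(\hat c_i).$$

Both numbers are positive. By (2), the relations of $G$ give $2\alpha=\hat\alpha$ and $2\hat\alpha=3\alpha$. Hence $4\alpha=3\alpha$, a contradiction. ∎

## 4. A criterion for biautomaticity

We measure angles in degrees. A piecewise Euclidean 2-complex is *non-positively curved* if every embedded cycle in every vertex link has length at least $360$. If it is compact and connected, its universal cover is then CAT(0), and its fundamental group is torsion-free [BH, II.4–5].

A *$(2,3,6)$-complex* is a finite complex made of congruent Euclidean triangles with angles $90,60,30$, glued so that all the angles at any one vertex are equal. We accordingly speak of $90$-, $60$- and $30$-vertices. Gersten and Short studied automatic structures for these complexes [GS2]. We deduce biautomaticity from two later theorems.

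Suppose that a complex is obtained from a connected graph by coning off a family of finite connected subgraphs. A *piece* is a path lying in two different members of the family. The complex is *graphical $C(6)$* if no cycle in a member of the family is a concatenation of fewer than six pieces.

- A group acting properly and cocompactly on a simply connected graphical $C(6)$ complex is systolic (Osajda–Prytuła [OP, Theorem F]).
- Systolic groups are biautomatic (Januszkiewicz–Świątkowski [JŚ, Theorem E]).

**Proposition 5.** *Let $X$ be a connected non-positively curved $(2,3,6)$-complex with connected vertex links. Then $\pi_1X$ is systolic, and hence biautomatic.*

*Proof.* The universal cover $\tilde X$ is simplicial. Indeed, its edges are geodesics and so are determined by their endpoints, and the link condition prevents two triangles from sharing two edges.

Let $\Theta\subset\tilde X$ be the graph spanned by the $60$- and $90$-vertices. For each $30$-vertex $p$, let $\Theta_p\subset\Theta$ be the union of the sides opposite $p$. This is a copy of the link of $p$. It is therefore finite and connected, and its cycles have at least twelve edges. The complex $\tilde X$ is obtained from $\Theta$ by coning off the subgraphs $\Theta_p$.

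Suppose that $p\ne q$ and that $\Theta_p\cap\Theta_q$ contains two edges meeting at a $60$-vertex. The link of that vertex then contains a cycle of four edges, which has length $240$. This is impossible. Since the two vertex types alternate in $\Theta$, a reduced piece has at most two edges. So $\tilde X$ is graphical $C(6)$, and the two quoted theorems apply. ∎

To build such complexes, put $\omega=e^{\pi\sqrt{-1}/3}$ and $\Lambda=\mathbb Z[\omega]$. Triangulate $\mathbb C$ by the barycentric subdivision of the equilateral tiling with vertex set $\Lambda$. Call a non-zero vector of $\Lambda$ *admissible* if its argument is a multiple of $30$.

A segment between lattice points with admissible difference is a union of edges. Its length lies in $\mathbb Z$ or in $\sqrt3\,\mathbb Z$. Its subdivision, including the vertex types, depends only on that length. Consequently, isometrically identifying such segments in lattice parallelograms with admissible sides produces a $(2,3,6)$-complex. In particular, we may use any rectangle with one side length in $\mathbb Z$ and the other in $\sqrt3\,\mathbb Z$.

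We also need a standard gluing lemma; compare [BH, II.11]. A length-preserving map from a graph to a 2-complex is *locally convex* if distinct directions at each point map to directions at distance at least $180$ in the link.

**Lemma 6.** *Let $Y$ be a non-positively curved 2-complex. Attach finitely many products $\Delta\times[0,h]$, with $\Delta$ a finite metric graph, by locally convex maps on both ends. The result is non-positively curved.*

*Proof.* A link in $Y$ changes by the addition of cones of radius $90$, each over a set of directions that are pairwise at least $180$ apart. An embedded cycle through exactly one new cone point has length at least $180+180$. A cycle through two or more new cone points has length at least $180$ in each of their cones. The products themselves are non-positively curved. ∎

## 5. The subgroup $H$

Let $\chi\colon G\to\mathbb Z/2$ send $\sigma,\rho,\hat\sigma,\hat\rho$ to $1$ and all other generators to $0$. Put $H=\ker\chi$.

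Consider the action of $H$ on the Bass–Serre tree of $G$. A $G$-orbit of vertices or edges splits into two $H$-orbits exactly when its stabilizers lie in $H$. It follows that $H$ is the fundamental group of the following graph of groups.

- There are two copies $B,B'$ of $B$. One edge identifies each $a_i$ with $a_i'$, and another identifies each $c_i$ with $c_i'$.
- There are two copies $\hat B,\hat B'$ of $\hat B$, joined in the same way.
- Eight cyclic edges between $B$ and $\hat B$ identify $c_i^2$ with $\hat a_i$, and $\hat c_i^{\,2}$ with $a_i^3$. Eight more do the same between $B'$ and $\hat B'$.

We realize this graph of groups by a non-positively curved complex. The essential point is that $B$ and $B'$ receive different metrics.

### The double

Assign admissible vectors to the generators of $B$ as follows. Each entry also shows the length and argument of the vector.

| | $x_i$ | $y_i$ | $a_i=x_i+y_i$ | $c_i=y_i+x_{i+1}$ |
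|---|---|---|---|---|
| $i$ even | $2\omega-1\quad(\sqrt3,\,90)$ | $1\quad(1,\,0)$ | $2\omega\quad(2,\,60)$ | $1+\omega\quad(\sqrt3,\,30)$ |
| $i$ odd | $\omega\quad(1,\,60)$ | $2-\omega\quad(\sqrt3,\,-30)$ | $2\quad(2,\,0)$ | $1+\omega\quad(\sqrt3,\,30)$ |

Let $S$ be the presentation complex of $B$, with each of its eight 2-cells shaped as the parallelogram spanned by the corresponding vectors. It is a union of eight flat tori. The diagonals representing the $a_i$ form an embedded wedge of four circles, which we call the *$a$-rose*. The $c$-rose is defined similarly.

Construct $S'$ for $B'$ in the same way, but give $x_i'$ the vector of $y_i$, and give $y_i'$ the vector of $x_i$. Then $a_i'$ has the same vector as $a_i$. Also $c_i'$ has the same vector as $c_i$, since

$$(2\omega-1)+(2-\omega)=\omega+1.$$

Let $D$ be obtained by gluing $S$ to $S'$ along their $a$-roses.

**Proposition 7.** *The complex $D$ is non-positively curved. Each loop $a_i$ and each of the two $c$-roses is locally convex in $D$.*

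Away from the base vertex, every link is a union of arcs of length $180$ joining two points, and the loops concerned are straight. So only the base vertex needs checking.

Let $\mathcal L$ and $\mathcal L'$ be its links in $S$ and $S'$. Write $g^+$ and $g^-$ for the two directions of a loop $g$. We call the pairs

$$\{x_0^\pm\},\ \{y_0^\pm\},\ \{x_1^\pm\},\ \dots,\ \{y_3^\pm\},$$

in this cyclic order, the *levels* of $\mathcal L$. The graph $\mathcal L$ is a necklace of eight circles of length $360$, one through each two consecutive levels. The circle through $x_i^\pm,y_i^\pm$ contains $a_i^\pm$ and is called an *$a$-circle*. The circle through $y_i^\pm,x_{i+1}^\pm$ contains $c_i^\pm$ and is called a *$c$-circle*.

The same description applies to $\mathcal L'$. The link in $D$ is $\mathcal L\cup\mathcal L'$, glued at the eight points $a_i^\pm$. Taking arguments defines a map from this link to the unit circle, which is an isometry on each of the sixteen circles. This map and the table give the following facts.

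**(L1)** A path between two directions is at least as long as the Euclidean angle between their vectors. In particular, a path from $g^+$ to $g^-$ has length at least $180$.

**(L2)** In either necklace, crossing an $a$-circle from one level to the next costs at least $90$. Crossing a $c$-circle costs at least $60$. Reaching a level from any $a$- or $c$-direction costs at least $30$.

**Lemma 8.** *Let $p,q$ be distinct $a$-directions, and let $\delta,\delta'$ be their distances in $\mathcal L,\mathcal L'$. Then $\delta,\delta'\ge120$ and $\delta+\delta'\ge360$.*

*Proof.* If $p$ and $q$ have the same index, use (L1). If their indices differ by two, then (L2) gives

$$\delta,\delta'\ge30+60+90+60+30=270.$$

It remains to consider $p=a_i^\varepsilon$ and $q=a_{i+1}^{\eta}$. A path going the long way round a necklace has length more than $270$. Any other path in $\mathcal L$ visits a point $y_i^\pm$ and later a point $x_{i+1}^\pm$, and likewise in $\mathcal L'$.

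The three angles between consecutive vectors in the sequence $a_i,y_i,x_{i+1},a_{i+1}$ are

$$(60,60,60)\ \text{ for }i\text{ even},\qquad (30,120,30)\ \text{ for }i\text{ odd}.$$

In $S'$ the two cases are interchanged. Changing the signs of the four vectors replaces some of the angles by their supplements. The number replaced is even if $\varepsilon=\eta$, and odd otherwise. So (L1) gives these lower bounds:

| angles | $\varepsilon=\eta$ | $\varepsilon\ne\eta$ |
|---|---|---|
| $(60,60,60)$ | $180$ | $240$ |
| $(30,120,30)$ | $180$ | $120$ |

One row applies to $\delta$ and the other to $\delta'$. Both columns sum to $360$. ∎

*Proof of Proposition 7.* Consider first an embedded cycle in one necklace. If it contains both points of some level, its length is at least $360$ by (L1). Otherwise it meets each level at most once, so it goes all the way round the necklace. Its length is then at least $4(90+60)$.

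Any other embedded cycle consists of an even number of arcs, lying alternately in $\mathcal L$ and $\mathcal L'$, each joining two distinct $a$-directions. If there are two arcs, their total length is at least $360$ by Lemma 8. If there are at least four, the total is at least $480$. Thus $D$ is non-positively curved.

The loops $a_i$ and $c_i$ are locally convex by (L1). For the $c$-rose of $S$, consider a shortest path between $c$-directions with different indices. There are three cases.

- The path leaves $\mathcal L$. It then contains an arc of $\mathcal L'$ joining distinct $a$-directions, so its length is at least $30+120+30$.
- The path stays in $\mathcal L$ and crosses at least two $a$-circles. Its length is then at least $180$.
- The path stays in $\mathcal L$ and crosses just one $a$-circle. It then joins $c_{i-1}^\pm$ to $c_i^\pm$ by way of $x_i^\pm$ and $y_i^\pm$. The line of $1+\omega$ makes angles $30$ and $60$, in some order, with the lines of $x_i$ and $y_i$. So the length is at least $30+90+60$.

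The same argument applies to the $c$-rose of $S'$. ∎

### Completion of the construction

*Proof of Theorem A(1).* Construct $\hat D=\hat S\cup\hat S'$ like $D$, with all vectors multiplied by $1+\omega$. They remain admissible. In both the primed and the unprimed halves, the loops have lengths

$$|a_i|=2,\qquad |c_i|=\sqrt3,\qquad |\hat a_i|=2\sqrt3,\qquad |\hat c_i|=3.$$

Form $X$ by attaching the following products to $D\sqcup\hat D$:

- a rose times $[0,1]$, joining the two $c$-roses of $D$;
- a rose times $[0,\sqrt3]$, joining the two $\hat c$-roses of $\hat D$;
- for each $i$, a cylinder of circumference $2\sqrt3$ and height $1$ joining $c_i^2$ to $\hat a_i$, and another for the primed loops;
- for each $i$, a cylinder of circumference $6$ and height $\sqrt3$ joining $\hat c_i^{\,2}$ to $a_i^3$, and another for the primed loops.

The complex $X$ realizes the graph of groups above, so $\pi_1X\cong H$. It is non-positively curved by Proposition 7 and Lemma 6. It is a $(2,3,6)$-complex, because it is assembled from lattice parallelograms along admissible segments. Its links are connected: this holds in $D$, in $\hat D$ and inside the products, and adding cones preserves connectedness. By Proposition 5, $H$ is biautomatic.

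Finally, $G$ is automatic because it is a finite extension of $H$. ∎

**Corollary 9.** *There is a torsion-free group that is neither biautomatic nor CAT(0), with a subgroup of index two that is both.*

*Proof.* Let

$$G^*=\{(g,n)\in G\times\mathbb Z:\chi(g)\equiv n\pmod 2\}.$$

Its torsion elements lie in $H\times\{0\}$, so it is torsion-free. The subgroup $H\times2\mathbb Z$ has index two and is biautomatic and CAT(0). The element $z=(1,2)$ is central, and $G^*/\langle z\rangle\cong G$.

Mosher proved that the quotient of a biautomatic group by a central subgroup is biautomatic [Mo]. So $G^*$ is not biautomatic.

Suppose that $G^*$ acts properly and cocompactly on a CAT(0) space. The minimal set of $z$ is invariant and splits as $Y\times\mathbb R$. The action respects this splitting, and $z$ acts only on $\mathbb R$, by a non-trivial translation [BH, II.6.8]. Hence $G$ acts cocompactly on the CAT(0) space $Y$. This action is proper, since an element moving $y\in Y$ a bounded distance has a lift moving $(y,0)$ a bounded distance. This contradicts Theorem A(2). ∎

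## 6. The group $E$ is automatic

From now on, $a_i,c_i,A,C$ refer to $B_2=\langle x_0,x_1\rangle\times\langle y_0,y_1\rangle$. Let $U$ and $U'$ be free groups of rank two, and put

$$V=(A\times U)*_AB_2*_C(C\times U').$$

With $\langle z\rangle$ infinite cyclic, define

$$E=\big\langle V\times\langle z\rangle,\ s_0,s_1\ \big|\ [s_i,z]=1,\quad s_0^{-1}a_0s_0=c_0z,\quad s_1^{-1}a_1s_1=c_1\big\rangle.$$

This is a multiple HNN extension of $V\times\langle z\rangle$ over subgroups isomorphic to $\mathbb Z^2$. So $E$ is torsion-free, and $z$ is central of infinite order. Put

$$Q=E/\langle z\rangle=\langle V,s_0,s_1\mid s_i^{-1}a_is_i=c_i\rangle.$$

**Lemma 10.** *A finite-index subgroup of $U$ has centralizer $A$ in $Q$, and centralizer $A\times\langle z\rangle$ in $E$. The same holds for $U'$ and $C$.*

*Proof.* View $Q$ as a graph of groups with vertex groups $B_2$, $A\times U$ and $C\times U'$. In the Bass–Serre tree, every edge at the vertex stabilized by $A\times U$ has stabilizer $A$. So a non-trivial subgroup of $U$ fixes only that vertex, and its centralizer lies in $A\times U$. A finite-index subgroup of $U$ has trivial centralizer in $U$. This proves the claim for $Q$. For $E$, multiply every vertex and edge group by $\langle z\rangle$. ∎

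**Lemma 11.** *The group $Q$ is biautomatic.*

*Proof.* Give both $x_i$ the vector $2\omega-1$, and give both $y_i$ the vector $1$. The presentation complex of $B_2$ becomes a metric product of two roses. All $a_i$ and $c_i$ have the admissible vector $2\omega$.

The $a$-rose and the $c$-rose lift to graphs of homotheties in the product of two trees. They are therefore locally convex. Attach six products of height $\sqrt3$: two with both ends on the $a$-rose, two with both ends on the $c$-rose, and a cylinder from $a_i$ to $c_i$ for each $i$.

The result is a $(2,3,6)$-complex with connected links and fundamental group $Q$. Apply Lemma 6 and Proposition 5. ∎

Every homomorphism $E\to\mathbb Z$ kills $z$. We now construct a substitute for a homomorphism sending $z$ to $1$, by using different homomorphisms on different cosets of $V$.

### A colouring of the Bass–Serre tree

Define three homomorphisms $V\to\mathbb Z$, all trivial on $U$ and $U'$, by the first four columns below. The remaining columns follow.

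| | $x_0$ | $y_0$ | $x_1$ | $y_1$ | $a_0$ | $c_0$ | $a_1$ | $c_1$ |
|---|---|---|---|---|---|---|---|---|
| $\xi_1$ | $0$ | $0$ | $0$ | $0$ | $0$ | $0$ | $0$ | $0$ |
| $\xi_2$ | $0$ | $0$ | $0$ | $2$ | $0$ | $0$ | $2$ | $2$ |
| $\xi_3$ | $2$ | $-1$ | $0$ | $0$ | $1$ | $-1$ | $0$ | $2$ |

Let $T$ be the Bass–Serre tree of $Q$ as an HNN extension of $V$. Its vertices are the cosets $qV$. The edge $q\langle a_i\rangle$, of *type* $i$, runs from $qV$ to $qs_iV$.

We colour the vertices by $\xi_1,\xi_2,\xi_3$ so that every edge from a vertex of colour $\xi$ to a vertex of colour $\xi'$ satisfies

$$\xi(a_0)=\xi'(c_0)+1\quad\text{(type 0)},\qquad \xi(a_1)=\xi'(c_1)\quad\text{(type 1)}. \tag{4}$$

The table shows that, for either type, any colour at either end is compatible with some colour at the other end. Give the root $V$ the colour $\xi_1$ and proceed outwards, always choosing the compatible colour of least index. The colour of a vertex is then a function $\operatorname{next}(\xi,s_i^{\pm1})$ of its parent's colour $\xi$ and of the stable letter crossed.

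Let $\Sigma$ consist of the standard generators of $V$, the letters $s_i$, and their inverses. We regard $\Sigma$ as a subset of both $Q$ and $E$. Weight the directed edges of the Cayley graph of $E$ as follows.

- An edge labelled $z^{\pm1}$ has weight $\pm1$.
- An edge labelled $s_i^{\pm1}$ has weight $0$.
- An edge labelled by $b\in\Sigma\cap V$, starting above $q\in Q$, has weight $\xi(b)$, where $\xi$ is the colour of $qV$.

Every defining relator has total weight zero, wherever it is read. For the relators of $V$, this holds because the colours are homomorphisms. For commutators with $z$, it holds because weights depend only on images in $Q$. For the last two relators it is (4).

Summing weights along paths from $1$ therefore defines a function $f\colon E\to\mathbb Z$ with

$$f(gz)=f(g)+1,\qquad |f(gb)-f(g)|\le2\quad(b\in\Sigma).$$

Consequently the map

$$\Phi\colon E\to Q\times\mathbb Z,\qquad \Phi(g)=(g\langle z\rangle,f(g)),$$

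is a bi-Lipschitz bijection.

### The automatic structure

Let $L\subseteq\Sigma^*$ be a biautomatic structure on $Q$. For $w=b_1\cdots b_n\in L$, let $\eta_j$ be the colour of $w(j)V$. Put $\kappa_j=\eta_j(b_j)$ if $b_j\in V$, and put $\kappa_j=0$ if $b_j$ is a stable letter. Over the finite alphabet

$$\{bz^k:b\in\Sigma,\ |k|\le2\}\cup\{z^{\pm1}\},$$

define

$$w^*=(b_1z^{-\kappa_1})\cdots(b_nz^{-\kappa_n}),\qquad L_E=\{w^*z^p:w\in L,\ p\in\mathbb Z\}.$$

**Proposition 12.** *The language $L_E$ is an automatic structure on $E$.*

*Proof.* The function $f$ vanishes on every prefix of $w^*$. So $\Phi$ carries the path $w^*z^p$ to the path that follows $w$ in $Q\times\{0\}$ and then moves to height $p$. In particular, $L_E\to E$ is bijective.

In $Q\times\mathbb Z$, two such paths with endpoints at bounded distance stay at bounded distance at equal times. This follows from (1) and Lemma 1(a). Since $\Phi$ is bi-Lipschitz, $L_E$ has the required fellow traveller property.

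It remains to prove regularity. By the Büchi–Elgot–Trakhtenbrot theorem, a language of finite words is regular if and only if it is definable in monadic second-order logic (MSO); see [Th]. We show that the colours $\eta_j$ along a word of $L$ are MSO-definable.

By Lemma 10, $\langle a_i\rangle$ is the centralizer in $Q$ of $U\cup\{a_i\}$. It is therefore quasiconvex. Hence a subword of a word of $L$ represents an element of $\langle a_i\rangle$ exactly when it labels a based loop in a certain fixed finite ball of the Schreier graph $\langle a_i\rangle\backslash Q$. A finite automaton can test this condition.

The word $w$ determines a walk in $T$ from the root. At a position $j$ with $b_j=s_i^{\pm1}$, the walk crosses the edge $p_j\langle a_i\rangle$. Here $p_j=w(j-1)$ if $b_j=s_i$, and $p_j=w(j)$ if $b_j=s_i^{-1}$. Two positions $j<k$ cross the same edge exactly when they have the same type $i$ and $p_j^{-1}p_k\in\langle a_i\rangle$. This element is represented by the corresponding subword of $w$. So the relation "$j$ and $k$ cross the same edge" is MSO-definable.

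In a walk from the root of a tree, the first crossing of an edge points away from the root, and successive crossings alternate in direction. Thus $(\eta_k)$ is the unique sequence with $\eta_0=\xi_1$ that satisfies these rules:

- If $b_k$ is not a stable letter, then $\eta_k=\eta_{k-1}$.
- If $k$ is the first crossing of its edge, then $\eta_k=\operatorname{next}(\eta_{k-1},b_k)$.
- If $j$ is the most recent earlier crossing of the edge crossed at $k$, then $\eta_k=\eta_{j-1}$.

These rules are MSO conditions. So the words $(b_1,\eta_1)\cdots(b_n,\eta_n)$, with $b_1\cdots b_n\in L$, form a regular language. The words $w^*$ are its image under a letter-to-letter map. Hence $L_E$ is regular. ∎

## 7. No finite-index subgroup of $E$ is biautomatic

We need a function that is additive and also detects the centre. We obtain it by measuring word length far out in the central direction.

**Lemma 13.** *Let $N$ have a biautomatic structure $L$. Let $\zeta$ be a central element of infinite order such that $\langle\zeta\rangle$ is the centralizer of a finite set. Then there are $\tau>0$ and a tame function $\psi\colon N\to\mathbb R$ such that:*

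1. *$\psi(g\zeta)=\psi(g)+\tau$ for all $g\in N$;*
2. *every coset $g\langle\zeta\rangle$ contains the value of a word $w\in L$ for which every factorization $w=uv$ satisfies*
$$\psi([w])=\psi([u])+\psi([v])+O(1).$$

*Proof.* By Proposition 3 and (3), there is $\tau>0$ with $\ell(\zeta^n)=\tau n+O(1)$ for $n\ge0$. Define

$$\psi(g)=\limsup_{n\to\infty}\big(\ell(g\zeta^n)-\tau n\big).$$

Since $\ell$ is tame, $\psi$ is finite and tame. Property 1 is immediate.

Fix a deterministic automaton for $L$. Call a state *central* if some loop at that state represents a positive power of $\zeta$, and fix one such loop for each central state. Call $w\in L$ *good* if its run visits a central state. We prove three claims.

*Claim 1. If $w$ is good, then $|w|=\psi([w])+O(1)$.*

Suppose that the chosen loop at a central state visited by $w$ has length $l$ and represents $\zeta^p$. Inserting it $k$ times gives, by uniqueness,

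$$\ell([w]\zeta^{kp})=|w|+kl.$$

Letting $k\to\infty$ shows that $l=\tau p$. Hence $\ell([w]\zeta^n)-\tau n=|w|$ whenever $n\ge0$ is divisible by $p$. Only finitely many values of $p$ occur. By tameness, the same equality holds up to $O(1)$ for every $n\ge0$. This proves the claim.

*Claim 2. If $uv$ is good, then $|u|=\psi([u])+O(1)$ and $|v|=\psi([v])+O(1)$.*

Replace $v$ by a shortest word $v'$ for which $uv'$ is good. Its length is at most twice the number of states, since its run need only reach a central state, if necessary, and then an accepting state. Apply Claim 1 to $uv'$ and use tameness. For $v$, replace $u$ by a word $u'$ of bounded length that reaches the same state and for which $u'v$ is good.

*Claim 3. For fixed $g$, the word $w\in L$ representing $g\zeta^n$ is good for all large $n$.*

By quasiconvexity of $\langle\zeta\rangle$, we can write $w(t)=\zeta^{n_t}e_t$, where the $e_t$ lie in a finite set depending only on $g$. We may take $n_0=0$ and $n_{|w|}=n$. The jumps $|n_{t+1}-n_t|$ are bounded in terms of $g$.

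So the number of times at which $n_t$ exceeds all its earlier values tends to infinity with $n$. For large $n$, two such times have the same state and the same $e_t$. The subword between them is a loop representing a positive power of $\zeta$. Thus $w$ is good.

Since $|uv|=|u|+|v|$, the three claims give property 2. ∎

*Proof of Theorem B.* By Proposition 12, $E$ is automatic. Suppose that it has a biautomatic subgroup $N$ of finite index. Passing to the normal core, we may assume that $N$ is normal.

Write $N\cap\langle z\rangle=\langle\zeta\rangle$, where $\zeta=z^k$ and $k>0$. By Lemma 10, $\langle\zeta\rangle$ is the common centralizer in $N$ of the finitely generated groups $U\cap N$ and $A\cap N$. So Lemma 13 provides $\psi$ and $\tau$.

We first transfer $\psi$ to $E$ by averaging. Choose a finite set $\Omega$ with $E=\bigsqcup_{r\in\Omega}Nr$. For $g\in Nr$, put $\nu(g)=gr^{-1}\in N$. Define

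$$\Psi(g,h)=\psi\big(\nu(g)^{-1}\nu(h)\big),\qquad \varphi(g)=\sum_{r\in\Omega}\Psi(r,rg).$$

The function $\Psi$ is invariant under the diagonal left action of $N$. It changes by a bounded amount when either argument moves a bounded distance. Since $\Omega g$ is again a transversal,

$$\sum_{r\in\Omega}\Psi(rg,rh)=\varphi(g^{-1}h). \tag{5}$$

It follows that $\varphi$ is tame. Also $\nu(g\zeta)=\nu(g)\zeta$, so

$$\varphi(g\zeta)=\varphi(g)+|\Omega|\tau. \tag{6}$$

Next we show that $\varphi$ is additive on $A$. Let $gh$ be a reduced product in $A$, put $P=A\times\langle z\rangle$, and fix $r\in\Omega$. By Lemma 10, the subgroup $r(P\cap N)r^{-1}$ is the centralizer in $N$ of $r(U\cap N)r^{-1}$. It is therefore quasiconvex in $N$. It lies at finite Hausdorff distance from $rP$ in $E$.

Use Lemma 13(2) to choose a word labelling a path from $\nu(r)$ to a point of $\nu(rgh)\langle\zeta\rangle$. This path stays within bounded distance of $rP$. Translate it by $r^{-1}$, adjust its endpoints by bounded amounts, and apply Lemma 2 with $Z=\langle z\rangle$. We find that the original path passes within bounded distance of $rg\langle z\rangle$, and hence of $\nu(rg)\langle\zeta\rangle$.

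Factor the word at such a point. By Lemma 13(2) and tameness,

$$\Psi(r,rgh)=\Psi(r,rg)+\Psi(rg,rgh)+O(1),$$

because the contributions of the powers of $\zeta$ cancel by Lemma 13(1). Summing over $r$ and using (5), we obtain

$$\varphi(gh)=\varphi(g)+\varphi(h)+O(1).$$

The same argument with $U'$ shows that $\varphi$ is additive on $C$. Proposition 4 now gives

$$\varphi^\infty(a_0)+\varphi^\infty(a_1)=\varphi^\infty(c_0)+\varphi^\infty(c_1).$$

On the other hand, the relations of $E$, together with (2) and (6), give

$$\varphi^\infty(a_1)=\varphi^\infty(c_1),\qquad \varphi^\infty(a_0)=\varphi^\infty(c_0z)=\varphi^\infty(c_0)+|\Omega|\tau/k.$$

Since $\tau>0$, this is a contradiction. ∎

## References

[AM] D. Ascari, F. Milizia, *Weakly bounded cohomology classes and a counterexample to a conjecture of Gromov*, Geom. Funct. Anal. 34 (2024); arXiv:2207.03972.

[B1] M. R. Bridson, *Combings of groups and the grammar of reparameterization*, Comment. Math. Helv. 78 (2003).

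[B2] M. R. Bridson, *The conjugacy and isomorphism problems for combable groups*, Math. Ann. 327 (2003).

[BH] M. R. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[BMS] G. Baumslag, A. Myasnikov, V. Shpilrain, *Open problems in combinatorial group theory*, online problem list, section "Hyperbolic and automatic groups".

[BRS] M. R. Bridson, T. R. Riley, A. W. Sale, *Conjugator length in finitely presented groups*, arXiv:2607.20401.

[E+] D. B. A. Epstein, J. W. Cannon, D. F. Holt, S. V. F. Levy, M. S. Paterson, W. P. Thurston, *Word Processing in Groups*, Jones and Bartlett, 1992.

[FS] R. Frigerio, A. Sisto, *Central extensions and bounded cohomology*, Ann. H. Lebesgue 6 (2023).

[Ge] S. M. Gersten, *The automorphism group of a free group is not a CAT(0) group*, Proc. Amer. Math. Soc. 121 (1994).

[GS1] S. M. Gersten, H. B. Short, *Rational subgroups of biautomatic groups*, Ann. of Math. 134 (1991).

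[GS2] S. M. Gersten, H. B. Short, *Small cancellation theory and automatic groups: Part II*, Invent. Math. 105 (1991).

[HV] S. Hughes, M. Valiunas, *Commensurating HNN-extensions: hierarchical hyperbolicity and biautomaticity*, Comment. Math. Helv. 99 (2024).

[JŚ] T. Januszkiewicz, J. Świątkowski, *Simplicial nonpositive curvature*, Publ. Math. IHÉS 104 (2006).

[LM] I. J. Leary, A. Minasyan, *Commensurating HNN extensions: nonpositive curvature and biautomaticity*, Geom. Topol. 25 (2021).

[Mo] L. Mosher, *Central quotients of biautomatic groups*, Comment. Math. Helv. 72 (1997).

[MS] A. Miasnikov, Z. Šunić, *Cayley graph automatic groups are not necessarily Cayley graph biautomatic*, LATA 2012, Lecture Notes in Comput. Sci. 7183.

[NR] W. D. Neumann, L. Reeves, *Regular cocycles and biautomatic structures*, Internat. J. Algebra Comput. 6 (1996).

[OP] D. Osajda, T. Prytuła, *Classifying spaces for families of subgroups for systolic groups*, Groups Geom. Dyn. 12 (2018); arXiv:1604.08478.

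[OS1] A. Yu. Olshanskii, M. V. Sapir, *Conjugacy problem in groups with quadratic Dehn function*, Bull. Math. Sci. 10 (2020).

[OS2] A. Yu. Olshanskii, M. V. Sapir, *Algorithmic problems in groups with quadratic Dehn function*, Groups Geom. Dyn. 16 (2022).

[Re] S. Rees, *The development of the theory of automatic groups*, arXiv:2205.14911.

[Th] W. Thomas, *Languages, automata, and logic*, in Handbook of Formal Languages, vol. 3, Springer, 1997.
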